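\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,lmodern,hyperref}

\title[Hard edge universality at low temperature]{Hard edge universality for Coulomb gases on~the~plane at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ze}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
  A planar Coulomb gas of $n$ particles in a radial field, squeezed by a
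  circular wall, puts a positive fraction of its particles in a layer of width
  $1/n$. At inverse temperature $\be=2$, determinantal formulas show that the
  local statistics of this layer are universal. We prove that for every
  $\be>4$, when the wall cuts the droplet, they converge to an ergodic point
  process which depends only on $\be$. We also obtain universal limits for
  every $\be>0$ when the field pushes the whole gas onto the wall, and in the
  weakly non-Hermitian regime of thin rings. The proofs rest on a uniqueness
  theorem for Gibbs states, obtained by exchanging long pieces of two
  independent configurations. No integrability or convexity of the energy is
  used.
\end{abstract}

\maketitle

\section{Introduction}

Place $n$ identical charges $z_1,\ldots,z_n$ in the closed unit disc, with
joint density proportional to
\begin{equation}\label{eq:gas}
  \prod_{j=1}^ne^{-nV(|z_j|)}\prod_{1\leq j<k\leq n}|z_j-z_k|^\be .
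\end{equation}
Here $\be>0$ is the inverse temperature, and the unit circle is a hard wall.
One may also view \eqref{eq:gas} as a gas on the whole plane conditioned on
$\max_j|z_j|\leq1$. We assume that $V$ is $C^2$ on $[0,1]$, that
$t\mapsto\max(tV'(t),0)$ is nondecreasing, and that $V'(1)<\be$. The
monotonicity holds for convex $V$ and for subharmonic fields, and the last
condition says that the wall does compress the gas. The empirical distribution
converges in probability to the equilibrium measure $\mu_V$, see for instance
\cite{BLW,ST}. This measure is rotationally invariant, gives mass
$\max(tV'(t),0)/\be$ to the disc of radius $t<1$, and puts the remaining mass
\[
m:=1-\max(V'(1),0)/\be>0
\]
on the wall. About $L:=mn$ particles thus line up along the circle. To see them
individually, we consider the $L$-periodic point process in the upper half
plane
\begin{equation}\label{eq:Xn}
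  X_n:=\bigl\{\ze\in\dC:\ e^{2\pi i\ze/L}\in\{z_1,\ldots,z_n\}\bigr\}.
\end{equation}
On compact sets this is asymptotically the linear zoom $\ze=L(z-1)/(2\pi i)$.
We write $\ze=x+iy$, and call $x$ the abscissa and $y$ the height.

\begin{remark}[Random matrices]\label{rk:rmt}
  For $\be=2$, a quadratic $V$ gives the Ginibre ensemble conditioned on a
  small spectral radius, and $V=0$ gives a truncated Haar unitary matrix
  \cite{ZS}. If $\be=2$ and $V'(1)\geq0$, the limit of $X_n$ is determinantal
  with kernel
  \[
  \int_0^1\!4\pi t\,e^{2\pi it(\ze-\bar\ze')}\,dt,
  \]
  see \cite{Seo,ACC}. Cronvall and Wennman \cite{CW} obtained the same limit
  without radial symmetry. For even $\be>2$ and quadratic $V$, the density
  \eqref{eq:gas} is the squared modulus of a Laughlin wave function.
\end{remark}

Chafa\"i and P\'ech\'e \cite{CP} proved that the Gumbel law of the largest
modulus is universal among radial gases without a wall when $\be=2$, and they
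raised the problem of edge universality for general $\be$. At a hard edge the
largest modulus is easy to handle. If $V'(1)\geq0$, a dilation of all the
particles and the law of large numbers give, for $u\geq0$,
\[
\lim_{n\to\infty}\dP\bigl(\max_j|z_j|\leq e^{-u/n^2}\bigr)
=\exp\Bigl(-\frac{u\be}{2}+u\int\!|z|V'(|z|)\,d\mu_V\Bigr)=e^{-\be m^2u/2}.
\]
The real question is whether the full process $X_n$ converges. For planar gases
at general $\be$, one has a large deviations principle for averaged local
statistics \cite{LS} and subsequential limits \cite{AS,Th1,Th2}, and a fluid
phase has recently been obtained in the bulk at high temperature \cite{BL}. At
low temperature, where the bulk is expected to order, we know of no earlier
convergence theorem for local statistics. We prove one here at the hard edge.

The limits are characterized as follows. Let $J$ be $[0,\infty)$ or $\dR$, and
let $W:J\to\dR$ be continuous. For a configuration $X$ in $\dR\times J$, set
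\[
\xi:=\sum_{\ze\in X}\de_x
\quad\text{and}\quad
\al:=\xi-dx.
\]
\emph{Layer $0$} is the set $\{|y|<1\}$, and \emph{layer $k\geq1$} is
$\{2^{k-1}\leq|y|<2^k\}$. Let $N_k$ be the number of points in layer $k$ with
$0\leq x<2^k$. A \emph{bump of scale $R\geq1$} is a $C^2$ function $f$,
supported in an interval of length $R$, with $|f^{(i)}|\leq R^{-i}$ for
$0\leq i\leq2$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.
A point process $X$, stationary under horizontal translations, is called a
\emph{Gibbs state} for $(\be,W)$ when:
\begin{itemize}
\item \textbf{(G1)} for every $p<\infty$, $\|N_k\|_p$ decays exponentially in
  $k$;
\item \textbf{(G2)} for every $p<\infty$, $\|\int f\,d\al\|_p$ is bounded
  uniformly over all bumps $f$ of all scales;
\item \textbf{(G3)} for every bounded interval $I$, given the points outside
  the strip $I\times J$ and the number $N$ of points inside, the latter have
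  density proportional to
  \begin{equation}\label{eq:dlr}
    \prod_{j=1}^Ne^{-W(y_j)-\be U(\ze_j)}\prod_{j<k}|\ze_j-\ze_k|^\be,
    \qquad
    U(\ze):=-\lim_{M\to\infty}
    \sum_{\substack{\ze'\in X,\ x'\notin I\\|x'|\leq M}}
    \log\Bigl|1-\frac{\ze}{\ze'}\Bigr|.
  \end{equation}
\end{itemize}
The limit exists by Lemma \ref{le:count}. The next theorem, proved in Section
\ref{se:unique}, underlies our other results.

\begin{theorem}[Uniqueness]\label{th:unique}
  For every $\be>0$ and every $W$, there is at most one Gibbs state for
  $(\be,W)$ in law, and it is ergodic.
\end{theorem}

Our main result is proved in Section \ref{se:hard}.

\begin{theorem}[Hard edge]\label{th:hard}
  Consider the gas \eqref{eq:gas}, and let $J=[0,\infty)$.
  \begin{enumerate}
  \item[(i)] If $V'(1)\geq0$ and $\be>4$, then $X_n$ converges in law to the
    Gibbs state with $W(y)=\pi\be y$. In particular, the limit does not depend
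    on $V$.
  \item[(ii)] If $V'(1)<0$, then for every $\be>0$, $X_n$ converges in law to
    the Gibbs state with $W(y)=(\pi\be+2\pi|V'(1)|)y$.
  \end{enumerate}
  In both cases all correlation measures converge vaguely. The limit has
  intensity $\rho(y)\,dx\,dy$, where $\rho$ is a probability density, and the
  moduli satisfy
  \begin{equation}\label{eq:moduli}
    \frac1L\sum_{j=1}^n\de_{\frac{L}{2\pi}\log(1/|z_j|)}
    \longrightarrow\rho(y)\,dy
    \quad\text{vaguely, in probability.}
  \end{equation}
\end{theorem}

A layer of width $1/n$ also forms without any wall when the field is strong. This
is the circular version of the weakly non-Hermitian regime of Fyodorov,
Khoruzhenko and Sommers \cite{FKS}, studied for $\be=2$ in \cite{AB,BS,Am}. The
following result is proved in Section \ref{se:ring}.

\begin{theorem}[Thin rings]\label{th:ring}
  Let $V$ be $C^2$ on $[0,\infty)$, with $\inf V''>0$ and $V'(1)=0$. Consider
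  the gas on $\dC^n$ with density proportional to
  $\prod_je^{-n^2V(|z_j|)}\prod_{j<k}|z_j-z_k|^\be$, and define $X_n$ by
  \eqref{eq:Xn} with $L=n$. For every $\be>0$, $X_n$ converges in law to the
  Gibbs state with
  \[
  J=\dR\quad\text{and}\quad W(y)=2\pi^2V''(1)y^2+\pi\be y.
  \]
  The correlation measures and the moduli converge as in Theorem
  \ref{th:hard}.
\end{theorem}

\subsection*{Entropy against energy}

On a line, the analogue of our Gibbs states is the $\mathrm{Sine}_\be$ process.
Its construction and characterizations use matrix models \cite{VV}, the
convexity of the energy of ordered particles \cite{BEY,EHL}, or loop equations
\cite{BH}; for the Gibbs formalism see \cite{DHLM,CL}. Once the particles can
leave the line, no matrix model is known for general $\be$, and the energy is
not convex.

We use instead the Landau--Peierls argument against phase coexistence in
dimension one, see Simon and Sokal \cite{SS}. If two different states existed,
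we could graft a piece of one into the other in about $\ell^2$ recognizable
ways inside a window of length $\ell$. This is impossible if a graft costs
$o(\log\ell)$ in energy. A plain graft costs at least a multiple of $\log\ell$,
as in the Ising chain with inverse square coupling, which does have a phase
transition \cite{FS}. Two facts remove this cost. The part due to the abscissas
is cancelled by a small deformation of the graft, given by a balayage, in the
spirit of the transport maps of \cite{BFG}. The part due to the heights has a
favorable sign.

\subsection*{Comments and open problems}

The condition $\be>4$ in Theorem \ref{th:hard}~(i) is used only for
\textbf{(G1)}. We prove that $\int_T^\infty\rho=O(T^{1-\be/2+\eps})$ for every
$\eps>0$, which gives a finite mean height when $\be>4$. For $\be=2$, Remark
\ref{rk:rmt} gives $\rho(y)\sim1/(4\pi y^2)$, so \textbf{(G1)} fails. We do not
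treat case (i) for $\be\leq4$, nor the soft edge of a macroscopic droplet.
Radial symmetry enters only through the stationarity and the a priori estimates
of Sections \ref{se:hard} and \ref{se:ring}. It would be natural to extend
these to general walls.

\section{Proof of Theorem \ref{th:unique}}\label{se:unique}

For $x<0$, the notation $[0,x]$ means $[x,0]$. We use the random measures on
$\dR$
\[
\nu:=\sum_{\ze\in X}y\,\de_x
\quad\text{and}\quad
\tau:=\sum_{\ze\neq\ze'\in X}\kappa(\ze,\ze')\,\de_x,
\quad\text{where}\quad
\kappa(\ze,\ze'):=\frac{(y-y')^2}{|\ze-\ze'|^2}.
\]
The first lemma has weaker assumptions than \textbf{(G1)} and \textbf{(G2)}, so
that it can serve in Section \ref{se:hard} too.

\begin{lemma}[Counting]\label{le:count}
  Let $X$ be stationary, with $\sup_k\|N_k\|_p<\infty$ for all $p$. The number
  of points of layer $k$ above an interval of length $R$ has $L^p$ norm at most
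  \begin{equation}\label{eq:count}
    2\|N_k\|_p\max\bigl(R2^{-k},(R2^{-k})^{1/p}\bigr).
  \end{equation}
  Hence $\xi([0,1])$ has all moments and, for $R\geq2$,
  \begin{equation}\label{eq:heights}
    \Bigl\|\sum_{|x|\leq R}\min(1+|y|,R)\Bigr\|_p\leq C_pR\log R.
  \end{equation}
  The intensities of $|\nu|$ and $\tau$ are at most $C\sum_k\|N_k\|_2$.

  Suppose moreover that $\|\int f\,d\al\|_p\leq C_p\log(2R)$ for all $p$ and
  all bumps of scale $R$. Then $\sup_x|\al([0,x])|/(1+|x|)^\eps$ has all
  moments for each $\eps>0$. Almost surely, the limit defining $U$ exists
  locally uniformly, and the symmetric sums $\sum_{|x|>M}1/\ze$ converge. Their
  $L^p$ norms are $O(M^{-1/2})$.
\end{lemma}

\begin{proof}
  The bound \eqref{eq:count} follows from stationarity, with the triangle
  inequality if $R\geq2^k$ and the superadditivity of $t\mapsto t^p$ otherwise.
  Summing over $k$ gives the next two claims and the bound on $|\nu|$. For
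  $\tau$, consider the pairs whose highest layer is $k$, and cut $\dR$ into
  blocks of length $2^k$. We have $\kappa\leq C(1+i)^{-2}$ for blocks which are
  $i$ apart, and two given blocks carry on average at most $C2^k\|N_k\|_2$ such
  pairs. So these pairs contribute at most $C\|N_k\|_2$ per unit length.

  The indicator of $[0,x]$ is a sum of $O(\log(2+|x|))$ bounded multiples of
  bumps and of two bounded functions supported in unit intervals. Thus
  $\|\al([0,x])\|_p\leq C_p\log^2(2+|x|)$. Summing high moments over integer
  $x$ bounds the supremum. Finally, $\sum1/x$ is controlled by integration by
  parts against $\al$, and $|1/\ze-1/x|\leq\min(|y|,|x|)/x^2$ by
  \eqref{eq:heights}. This also gives the convergence in \eqref{eq:dlr}, since
  $\log|1-\ze/\ze'|=-\Re(\ze/\ze')+O(|\ze|^2/x'^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
  Let $X^+$ and $X^-$ be independent Gibbs states for $(\be,W)$. Objects
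  attached to them carry the same superscripts. Fix a $C^1$ function $f_0\geq0$
  with compact support, and put $\ph_t(X):=\exp(-\sum_{\ze\in X}f_0(\ze-t))$.
  By the ergodic theorem, the averages over $[0,x]$ of the measures
  $\ph_t\,dt$, $\nu$ and $\tau$ converge almost surely, as $x\to\pm\infty$, to
  invariant random variables $\bar\ph$, $\bar\nu$ and $\bar\tau$.

  It suffices to show that $\bar\ph^+=\bar\ph^-$ almost surely. Indeed, by
  independence both then equal one constant. Since $\bar\ph$ is the Laplace
  functional at $f_0$ of the conditional law given the invariant
  $\sigma$-field, uniqueness and ergodicity follow. Suppose the contrary. After
  possibly exchanging the signs, there are $c_0\in\dR$ and $\eta>0$ such that
  \[
  E:=\{\bar\ph^+>c_0+2\eta,\ \bar\ph^-<c_0-2\eta\}
  \quad\text{has probability}\quad p_0>0.
  \]

  \emph{Good points.} By \textbf{(G1)}, we can fix $\eps\in(0,1/10)$ such that
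  the expected number of points with $|y|>|x|^{1-4\eps}$ is finite. Let $q_i$
  be the supremum of $|\int f\,d\al|$ over the $C^4$ functions $f$ supported in
  $[-2^i,2^i]$ with $|f^{(l)}|\leq2^{-il}$ for $l\leq4$. Write such an $f$ as a
  fixed cutoff times a Fourier series on $[-2^{i+1},2^{i+1}]$. The $j$th
  coefficient is $O((1+|j|)^{-4})$, and the $j$th mode, once cut off, is
  $O(1+j^2)$ times a bump. So \textbf{(G2)} gives $\sup_i\dE q_i<\infty$.

  Let $\ell$ be a large integer. We say that $0$ is \emph{good} if both $X^+$
  and $X^-$ satisfy:
  \begin{enumerate}
  \item[(a)] no abscissa lies in $[-1/K,1/K]$, every point has
    $|y|\leq K(1+|x|)^{1-4\eps}$, and
    \[
    |\al([0,x])|\leq K(1+|x|)^\eps,\qquad
    (|\nu|+\tau)([0,x])\leq K(1+|x|)\qquad\text{for all }x\in\dR;
    \]
  \item[(b)] $\sum_{i\geq0}q_i\min(1,\ell2^{-i})\leq K\log\ell$;
  \item[(c)] for $|x|\geq R_0$, the averages of $\ph_t\,dt$, $\nu$, $\tau$ over
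    $[0,x]$ are within $\de$ of $\bar\ph$, $\bar\nu$, $\bar\tau$.
  \end{enumerate}
  Other good points are defined by translation. We first choose $K$,
  independent of $\ell$, so that the probability that (a) or (b) fails is at
  most $p_0/8$. The number $\de\in(0,\eta)$ will be chosen later. Given $\de$,
  we choose $R_0$ so that (c) fails with probability at most $p_0/8$. In the
  rest of this section, $C$ and $O(\cdot)$ may depend on $\be,\eps,K,f_0$,
  while $C'$ may also depend on $\eta,\de,R_0$. None of them depends on $\ell$.

  For integers $1\leq a<b\leq\ell$ with $b-a\geq\ell^{3/4}$, let $E_{ab}$ be
  the event that $E$ holds, that $a$ and $b$ are good, and that
  $\xi^+(I)=\xi^-(I)$, where $I=(a,b)$. With probability at least $p_0/2$, the
  event $E$ holds and at least half of the integers in $[1,\ell]$ are good. In
  that case the integer-valued function $x\mapsto(\xi^+-\xi^-)([0,x])$ takes at
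  most $C\ell^\eps$ values on $[1,\ell]$, by (a). By the Cauchy--Schwarz
  inequality, it takes equal values on at least $\ell^{2-\eps}/C$ pairs of good
  integers. Only $O(\ell^{7/4})$ pairs are closer than $\ell^{3/4}$. Hence, for
  large $\ell$,
  \begin{equation}\label{eq:many}
    \sum_{a,b}\dP(E_{ab})\geq p_0\,\ell^{2-\eps}/C.
  \end{equation}

  \emph{The exchange.} Work on $E_{ab}$, and put
  $r(x):=1+\operatorname{dist}(x,\{a,b\})$. Lemma \ref{le:h} provides a
  function $h$ supported in $I$, with $|h'|\leq1/2$, which depends only on the
  points outside $I\times J$. Define
  \[
  \widetilde X^\pm:=\{\ze\in X^\pm:x\notin I\}\cup
  \{\ze\pm h(x):\ze\in X^\mp,\ x\in I\}.
  \]
  Given the outer points and the common number $N$ of inner points, this is a
  diffeomorphism of $(I\times J)^{2N}$. It preserves the heights. So it
  multiplies the product of the two densities \eqref{eq:dlr} by
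  $e^{-\be\Delta}$, where $\Delta$ is the change in the sum of
  $-\log|\ze-\ze'|$ over the pairs of both configurations. Write
  \begin{equation}\label{eq:split}
    -\log|\ze-\ze'|=-\log|x-x'|-g(|x-x'|,y-y'),
    \qquad g(t,y):=\tfrac12\log(1+y^2/t^2),
  \end{equation}
  and accordingly $\Delta=\Delta_1+\Delta_2$. By Lemmas \ref{le:horizontal} and
  \ref{le:vertical}, the Jacobian is at least $1/C$ and
  $\Delta\leq C\de\log\ell+C'$. We choose $\de$ so that $\be C\de\leq1/2$. By
  \textbf{(G3)} and a change of variables, every event $H_{ab}$ containing the
  image of $E_{ab}$ satisfies
  \begin{equation}\label{eq:cost}
    \dP(E_{ab})\leq C'\ell^{1/2}\,\dP(H_{ab}).
  \end{equation}

  \emph{Recognizing the graft.} By (a), a unit interval around $t$ carries at
  most $Cr(t)^\eps$ abscissas. So for $t\in I$ with $r(t)\geq C$, the bounds
  \eqref{eq:h1} give
  $|\ph_{t+h(t)}(\widetilde X^+)-\ph_t(X^-)|\leq Cr(t)^{2\eps-1}$. Therefore,
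  for $1\leq R\leq\ell^{3/4}/2$,
  \[
  \int_a^{a+R}\!\bigl(\ph_t(\widetilde X^+)-\ph_t(X^-)\bigr)dt=O(R^{2\eps}),
  \qquad
  \int_{a-R}^{a}\!\bigl(\ph_t(\widetilde X^+)-\ph_t(X^+)\bigr)dt=O(1).
  \]
  By (c) and the definition of $E$, there is $R_1\leq C'$ with the following
  property. For every $R\in[R_1,\ell^{3/4}/2]$, the average of
  $\ph_t(\widetilde X^+)$ is larger than $c_0$ on $[a-R,a]$ and smaller than
  $c_0$ on $[a,a+R]$. We then call $a$ a \emph{drop} of $\widetilde X^+$. In
  the same way $b$ is a \emph{rise}, defined with the reverse inequalities.

  We can thus take for $H_{ab}$ the event that $a$ is a drop and $b$ a rise of
  the first configuration. The distance between two drops of one configuration
  cannot lie in $[R_1,\ell^{3/4}/2]$. So a configuration has at most
  $C'\ell^{1/4}$ integer drops in $[1,\ell]$, and likewise for rises. Hence
  $\sum_{a,b}\dP(H_{ab})\leq C'\ell^{1/2}$. With \eqref{eq:many} and
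  \eqref{eq:cost} this gives $p_0\ell^{2-\eps}\leq C'\ell$, which is false for
  large $\ell$.
\end{proof}

In the three remaining lemmas we work on $E_{ab}$ and set $d:=b-a$. Let $\gamma$
be the restriction of $\xi^+-\xi^-$ to $\dR\setminus I$, and let
$v(x):=-\int\log|x-t|\,\gamma(dt)$ on $I$. This potential is defined up to an
additive constant, and integrals over unbounded sets are symmetric limits. By
(a) and integration by parts,
\begin{equation}\label{eq:v}
  |v'|\leq Cr^{\eps-1}\quad\text{and}\quad|v''|\leq Cr^{\eps-2}
  \quad\text{on }I.
\end{equation}

\begin{lemma}[Screening displacement]\label{le:h}
  There is a smooth function $h$ with compact support in $I$, determined by
  $\gamma$, such that
  \begin{equation}\label{eq:h1}
    |h'|\leq1/2\quad\text{and}\quad
    |h^{(l)}|\leq Cr^{\eps-l}\quad(0\leq l\leq3),
  \end{equation}
  \begin{equation}\label{eq:h2}
    \sum_{j\geq0}\ \sup_{2^j\leq r<2^{j+1}}\bigl(r|h'|+r^2|h''|\bigr)
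    \leq C\log\ell,
  \end{equation}
  and such that $w(x):=-\int\log|x-x'|\,h'(x')\,dx'$ satisfies
  $|(w-v)'|\leq Cr^{-2}$ on $I$.
\end{lemma}

\begin{proof}
  For $t\notin[a,b]$, the balayage of $\de_t$ onto $I$ minus the arcsine law of
  $I$ has density
  \[
  B(x,t)=\frac1{\pi\sqrt{(x-a)(b-x)}}
  \Bigl(\frac{\sqrt{(t-a)(t-b)}}{|x-t|}-1\Bigr),
  \]
  see \cite[Section II.4]{ST}. It has integral zero, and on $I$ its logarithmic
  potential differs from that of $\de_t$ by a constant. Define $h_0$ by
  $h_0(a)=0$ and $h_0'(x)=\int B(x,t)\,\gamma(dt)$.

  By symmetry, we only estimate the contribution of $t=a-u$ with $u>0$. Use a
  smooth dyadic partition of unity in $u$, and suppose first that $r(x)\geq2$.
  The prefactor in $B$ is $O((rd)^{-1/2})$. For $u\asymp2^i\leq d$, the bracket
  is the sum of $-1$ and a function of size $O(\sqrt{d2^i}/(2^i+r))$. For
  $u\asymp2^i>d$, it has size $O(d2^{-i})$. Each derivative in $u$ brings a
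  factor $O(2^{-i})$, and each derivative in $x$ a factor $O(1/r)$. The piece
  $u\leq2$ involves at most $C$ points. Let $\hat q_i$ be one plus the sum of
  the quantities $q_{i+2}$ of $X^+$ and $X^-$ at $a$ and $b$. For
  $r\asymp2^j$ and $l=1,2,3$ we get
  \[
  r^l|h_0^{(l)}|\leq C\sum_{2^i\leq d}\hat q_i\,2^{-|i-j|/2}
  +C\sqrt{\frac{2^j}{d}}\sum_{i\geq0}\hat q_i\min(1,d2^{-i}).
  \]
  By (a) we have $\hat q_i\leq C2^{\eps i}$, so the right side is at most
  $Cr^\eps$. By (b), its sum over $2^j\leq d$ is at most $C\log\ell$. When
  $r(x)\leq2$, the same decomposition gives
  $|h_0'(x)|\leq C\operatorname{dist}(x,\{a,b\})^{-1/2}$, because $u\geq1/K$ on
  the support of $\gamma$. These bounds also justify the passage to the limit
  from truncations of $\gamma$. Hence $h_0(b)=0$, $|h_0|\leq Cr^\eps$, and the
  potential of $h_0'$ equals $v$ on $I$ up to a constant.

  Multiply $h_0$ by a smooth cutoff at scale $r_0$, equal to $0$ for
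  $r\leq r_0$ and to $1$ for $r\geq2r_0$. If $r_0$ is a large constant, the
  product $h$ satisfies \eqref{eq:h1} and \eqref{eq:h2}. For $r\geq4r_0$,
  \[
  |(w-v)'(x)|=\Bigl|\int\frac{(h_0-h)(x')}{(x-x')^2}\,dx'\Bigr|\leq Cr^{-2}.
  \]
  For $r\leq4r_0$, both $v'$ and $w'$ are bounded, by \eqref{eq:v} and
  \eqref{eq:h1}.
\end{proof}

\begin{lemma}[Energy of the abscissas]\label{le:horizontal}
  Both $\Delta_1$ and the logarithm of the Jacobian of the exchange are $O(1)$.
\end{lemma}

\begin{proof}
  Let $x_*=(a+b)/2$. Integrate by parts on each side of $x_*$, using the
  primitive of $\al=\al^\pm$ which vanishes at the nearer endpoint of $I$. For
  $F$ of class $C^1$ and $o(|x|^{-\eps})$ at infinity, this gives
  \begin{equation}\label{eq:ipp}
    \Bigl|\int F\,d\al\Bigr|\leq C\int|F'|\,r^\eps\,dx+Cd^\eps|F(x_*)|.
  \end{equation}
  Call $F$ \emph{small} if $|F|+r|F'|\leq Cr^{2\eps-1}$. In that case
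  $\int F\,d\al=O(1)$. Since $h'$ is small and $\int h'=0$, we have
  $\int h'\,d\xi=O(1)$. Also $\int h'^2\,d\xi=O(1)$. This bounds the logarithm
  of the Jacobian, which is $\int\log(1+h')\,d\xi^-+\int\log(1-h')\,d\xi^+$.

  Put $s(x,x'):=(h(x)-h(x'))/(x-x')$, and write $r=r(x)$ and $\tilde r=r(x')$.
  Distinguishing whether $|x-x'|\leq r/2$ or not, we get from \eqref{eq:h1}
  \[
  |s|\leq C(r+\tilde r)^{\eps-1},\qquad
  |\partial_xs|\leq\frac{Cr^{\eps-1}}{r+\tilde r},\qquad
  |\partial_x\partial_{x'}s|\leq
  C\,\frac{r^{\eps-1}+\tilde r^{\eps-1}}{(r+\tilde r)^2}.
  \]
  By these bounds and \eqref{eq:ipp}, the functions
  \[
  x\mapsto\int s(x,x')\,\al(dx')
  \quad\text{and}\quad
  x\mapsto\int s(x,x')^2\,(\xi(dx')+dx')
  \]
  are small, and $\iint|s|^3\,d\xi\,d\xi=O(1)$. We also have the classical
  identities
  \[
  \int s(x,x')\,dx'=w(x),\qquad\iint s\,dx\,dx'=0,\qquad
  \frac12\iint s^2\,dx\,dx'=\int wh'.
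  \]
  Expand the logarithm to second order and write $\xi=dx+\al$. The diagonal
  terms were bounded above. We find that moving the points of $X^\mp$ by
  $\pm h$ changes the energy of its abscissas by
  \[
  -\frac12\iint_{x\neq x'}\log(1\pm s)\,d\xi^\mp d\xi^\mp
  =\mp\int w\,d\al^\mp+\frac12\int wh'+O(1).
  \]
  Exchanging the outer points afterwards adds
  \[
  \int_Iv(x+h)\,d\xi^--\int_Iv(x-h)\,d\xi^+
  =\int_Iv\,d(\xi^--\xi^+)-2\int vh'+O(1).
  \]
  Here we used Taylor's formula, \eqref{eq:v}, and the fact that $v'h$ is
  small. Since $\int w\,d\gamma=\int vh'$, the three contributions add up to
  \[
  \Delta_1=\int_I(w-v)\,(d\xi^+-d\xi^-+h'\,dx)+O(1).
  \]
  The measure in this integral has total mass zero on $I$, and its primitive is
  $O(r^\eps)$. As $|(w-v)'|\leq Cr^{-2}$, the integral is $O(1)$.
\end{proof}

\begin{lemma}[Energy of the heights]\label{le:vertical}
  We have $\Delta_2\leq C\de\log\ell+C'$.
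\end{lemma}

\begin{proof}
  By (a), each configuration satisfies
  \begin{equation}\label{eq:y2}
    \sum_{r\leq R}|y|\leq CR
    \quad\text{and}\quad
    \sum_{r\leq R}(1+y^2)\leq CR^{2-4\eps}
    \qquad(R\geq1).
  \end{equation}

  \emph{Pairs with one inner and one outer point.} Their horizontal distance
  $t$ is at least $(r+\tilde r)/C$. Since
  $\partial_y^2g=t^{-2}(1+O(y^2/t^2))$, the bound on the heights in (a) gives
  \begin{equation}\label{eq:g}
    g(t,y-y')=g(t,y)+g(t,y')-\frac{yy'}{(1+t)^2}+O\bigl(|yy'|\,t^{-2-\eps}\bigr).
  \end{equation}
  By \eqref{eq:y2}, the error terms sum to $O(1)$, before and after the
  exchange.

  Fix a point $\ze$, inner or outer, and sum $g(t,y)$ over the points of the
  other kind. We have $|\partial_tg|\leq y^2/t^3$. The discrepancies counted
  from $a$ and $b$ are $O(r^\eps)$ before the exchange, and also after it, by
  \eqref{eq:h1}. Integrating by parts as in \eqref{eq:ipp}, the sum equals the
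  Lebesgue integral of $g(|x-\cdot|,y)$ over $\dR\setminus I$ or over $I$, up
  to $O(y^2r^{\eps-2})$. This integral does not depend on the configuration to
  which $\ze$ belongs, and it changes by $O(y^2r^{\eps-2})$ when $\ze$ is moved
  by $\pm h(x)$. By \eqref{eq:y2}, the first two terms in \eqref{eq:g} thus
  contribute $O(1)$ to $\Delta_2$.

  In the third term, the displacement changes $t$ by $O(t^\eps)$, which is
  absorbed in the error. With $\theta:=\nu^+-\nu^-$, this term contributes
  \begin{equation}\label{eq:dipole}
    -\int_I\int_{\dR\setminus I}\frac{\theta(dx')\,\theta(dx)}{(1+|x-x'|)^2}.
  \end{equation}
  Write $\theta=\bar\theta\,dx+\theta_0$, where $\bar\theta=\bar\nu^+-\bar\nu^-$
  and $|\bar\theta|\leq2K$. The part of \eqref{eq:dipole} proportional to
  $\bar\theta^2$ is nonpositive, and we discard it. The rest has the form
  $\int_IF_1\,d\theta_0+\int_{\dR\setminus I}F_2\,d\theta_0$, with
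  $|F_i|+r|F_i'|\leq Cr^{-1}\min(1,d/r)$. By (a) and (c), the primitive of
  $\theta_0$ from the nearer endpoint is at most $2\de r+C'$ in absolute value.
  Integration by parts bounds the rest by $C\de\log\ell+C'$.

  \emph{Pairs of inner points.} Their horizontal distance is multiplied by
  $1\pm s$. Since $t\partial_tg=-\kappa$ and $|t\partial_t\kappa|\leq2\kappa$,
  the term $-g$ changes by $\pm\kappa s+O(\kappa s^2)$. The errors sum to at
  most $C\int r^{2\eps-2}\,d\tau=O(1)$. Moreover
  $|s(x,x')-h'(x)|\leq Cr^{\eps-1}\min(1,|x-x'|/r)$, so
  \[
  \Bigl|\sum_{\text{inner pairs}}\kappa s-\frac12\int h'\,d\tau\Bigr|
  \leq C\sum_{\ze:\,x\in I}r^{\eps-1}\sum_{\ze'\neq\ze}
  \frac{1+y^2+y'^2}{(1+|x-x'|)^2}\min\Bigl(1,\frac{|x-x'|}r\Bigr).
  \]
  Consider the terms with $r\asymp R$, and recall that unit intervals there
  carry $O(R^\eps)$ abscissas. By \eqref{eq:y2}, the terms with
  $\tilde r\leq CR$ sum to at most
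  \[
  CR^{\eps-1}\cdot R^{2-4\eps}\cdot R^{\eps-1}\log(2R)=CR^{-2\eps}\log(2R),
  \]
  and the others to at most $CR^{\eps-1}R^{1-4\eps}$. Both bounds are summable
  over dyadic $R$. Finally $\int h'\,d\tau=\int h'\,(d\tau-\bar\tau\,dx)$. By
  integration by parts, (c) and \eqref{eq:h2}, this is at most
  $C\de\log\ell+C'$ in absolute value.
\end{proof}

\section{Proof of Theorem \ref{th:hard}}\label{se:hard}

In the variables $z_j=e^{2\pi i\ze_j/L}$, with $x_j\in\dR/L\mathbb Z$ and
$y_j\geq0$, the density is proportional to
\begin{equation}\label{eq:cyl}
  \prod_je^{-W_n(y_j)}\prod_{j<k}\Bigl|\sin\frac{\pi(\ze_j-\ze_k)}L\Bigr|^\be,
  \qquad
  W_n(y):=nV(e^{-2\pi y/L})+(\be(n-1)+4)\frac{\pi y}L.
\end{equation}
Distances between particles are measured on this cylinder. We have
$|W_n''|\leq C/n$ and, locally uniformly,
\begin{equation}\label{eq:Wlim}
  W_n(y)-W_n(0)+\pi\be\,\frac{1-m}m\,y\longrightarrow W(y),
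\end{equation}
where $W$ is given in the theorem. Let $\rho_n(y)$ be the intensity of $X_n$.
For a polynomial $P$ of degree $n-1$, the mean of $|P|^\be$ on the circle of
radius $t$ is nondecreasing in $t$, and it is nonincreasing once divided by
$t^{\be(n-1)}$. Therefore
\begin{equation}\label{eq:lip}
  \log\rho_n+W_n\quad\text{is Lipschitz with constant}\quad\pi\be(n-1)/L.
\end{equation}
Since $\int\rho_n=n/L$, the functions $\rho_n$ are locally bounded uniformly in
$n$. Thus $(X_n)$ is tight, and its limit points are stationary with absolutely
continuous intensity. From now on $X$ is a limit point, and $n\to\infty$ along
the corresponding subsequence.

\begin{proof}[Proof of Theorem \ref{th:hard}]
  Lemma \ref{le:crowd} gives $\sup_k\|N_k(X)\|_p<\infty$ for all $p$. The mean
  $\dE N_k(X)$ decays exponentially in $k$. In case (i) this is Lemma
  \ref{le:thin}. In case (ii) we have $L=n$, and \eqref{eq:Wlim} and
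  \eqref{eq:lip} bound the intensity of $X$ by $Ce^{-2\pi|V'(1)|y}$. The
  inequality $(\dE N_k^p)^2\leq\dE N_k\,\dE N_k^{2p-1}$ now gives
  \textbf{(G1)}. Lemma \ref{le:rigid} then gives \textbf{(G2)}, and Lemma
  \ref{le:dlr} gives \textbf{(G3)}. By Theorem \ref{th:unique}, all limit
  points coincide and are ergodic. The moment bounds of Lemma \ref{le:crowd}
  give the convergence of the correlation measures, and \textbf{(G2)} gives
  $\int\rho=1$.

  Let $f$ be continuous with compact support in $J$. The quantity
  $L^{-1}\sum_jf(y_j)$ is the average over $t$ of
  $R^{-1}\sum_{x_j\in[t,t+R]}f(y_j)$. By rotation invariance,
  \[
  \limsup_{n\to\infty}\dE\Bigl|\frac1L\sum_jf(y_j)-\int f\rho\Bigr|
  \leq\dE\Bigl|\frac1R\sum_{\ze\in X,\ 0\leq x\leq R}f(y)-\int f\rho\Bigr|.
  \]
  The right side tends to $0$ as $R\to\infty$ by ergodicity. This proves
  \eqref{eq:moduli}.
\end{proof}

All the lemmas below hold for every $\be>0$. The first one adapts the isotropic
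averaging method of Thoma \cite{Th1,Th2}.

\begin{lemma}[Overcrowding]\label{le:crowd}
  For all $p$ and $2^{k+1}\leq L$, we have $\|N_k(X_n)\|_p\leq C_p(1+4^k/n)$.
\end{lemma}

\begin{proof}
  Let $B$ be a disc of radius $r\leq L/8$ such that the concentric disc $3B$
  lies in $\{y>0\}$. Let $\varpi$ be the conditional density of $\ze_1$ given
  the other particles, and let $N'$ be the number of these which lie in $B$. On
  $3B$, the function $W_n$ is affine up to $O(r^2/n)$. Apply the
  Poisson--Jensen formula in the concentric disc of radius $t\in[2r,3r]$, whose
  Green function is bounded below on $B\times B$. Then use Jensen's inequality
  and average over $t$. This gives, for some $c>0$,
  \[
  e^{cN'}\varpi(\ze)\leq Ce^{Cr^2/n}r^{-2}\int_{3B}\varpi
  \qquad(\ze\in B).
  \]
  Integrating over $B$ and over the other particles, we get
  \begin{equation}\label{eq:crowd}
    \dE\bigl[X_n(B)e^{cX_n(B)}\bigr]\leq Ce^{Cr^2/n}\,\dE X_n(3B),
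  \end{equation}
  where $X_n(B)$ is the number of points in $B$. Put $a_k=\dE N_k$. For
  $k\geq1$, cover the box defining $N_k$ by a bounded number of discs of radius
  $2^{k-4}$. With a smaller $c$, we obtain
  \begin{equation}\label{eq:crowd2}
    \dE\bigl[N_ke^{cN_k}\bigr]\leq Ce^{C4^k/n}(a_{k-1}+a_k+a_{k+1}).
  \end{equation}

  For $k=0$, use the half cylinders $\{y<t\}$, $t\in[2,3]$, in place of the
  discs. The Poisson--Jensen formula applies there because
  $\log|\sin(\pi(\ze-\ze_j)/L)|+\pi y/L$ is bounded as $y\to-\infty$. As the
  mean number of particles per unit length is $n/L$, we get
  $\dE[N_0e^{cN_0}]\leq C$.

  Now maximize $a_k/(1+4^k/n)$ over $2^k\leq L$. This ratio is bounded at the
  two extreme values of $k$, since $a_k\leq2^kn/L$. At an interior maximum, the
  last factor in \eqref{eq:crowd2} is at most $Ca_k$, while the left side is at
  least $a_ke^{ca_k}$ by convexity. Hence $a_k\leq C(1+4^k/n)$ for all
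  $2^k\leq L$. By \eqref{eq:crowd2} again, $\dE e^{cN_k}\leq Ce^{C4^k/n}$,
  which gives the lemma.
\end{proof}

Put $Y:=n^{1/4}$. A particle is \emph{low} if $|y|\leq4Y$, and \emph{high}
otherwise. By Lemma \ref{le:crowd}, the bounds \eqref{eq:count} and
\eqref{eq:heights} hold for the low particles, uniformly in $n$. Define
\[
c_L(\ze):=\frac\pi L\cot\frac{\pi\ze}L,\qquad
F(\ze):=\sum_{j\text{ high}}c_L(\ze-\ze_j),\qquad
G(\ze):=\sum_{j\text{ low}}c_L(\ze-x_j).
\]

\begin{lemma}[Field of the bulk]\label{le:bulk}
  The supremum of $|F-i\pi(1-m)/m|$ over $|x|\leq Y$, $0\leq y\leq2Y$ tends to
  $0$ in every $L^p$. The number $n_0$ of low particles satisfies $n_0/L\to1$
  in every $L^p$.
\end{lemma}

\begin{proof}
  Let $-Y\leq\Im\ze\leq3Y$, and let $\eps>0$ be small. The function $\Im F$ is
  a sum of periodized Poisson kernels. By Lemma \ref{le:crowd}, the particles
  with $4Y<y_j\leq\eps n$ contribute at most $C\sum_k(2^{-k}+2^k/n)\leq
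  C(1/Y+\eps)$ to it in $L^p$, where the sum runs over the relevant layers.
  Their expected number is at most $CL(1/Y+\eps)$. For the other high
  particles, write
  \[
  c_L(\ze-\ze_j)=\frac{i\pi}L\,\frac{z+z_j}{z-z_j},\qquad z=e^{2\pi i\ze/L}.
  \]
  Here $|z|\to1$, and $|z_j|$ stays away from $1$. We use the convergence of
  the empirical distribution to the radial measure $\mu_V$, and then let
  $\eps\to0$. This gives the claim on $n_0$, and
  $\|\Im F(\ze)-\pi(1-m)/m\|_p\to0$ uniformly in $\ze$.

  The function $F$ is holomorphic and periodic below height $4Y$, and it is
  purely imaginary at $-i\infty$. The theorem of M.~Riesz on conjugate
  functions, applied on horizontal lines, and rotation invariance then give
  $\|\Re F(\ze)\|_p\to0$ uniformly. The mean value property on discs of radius
  $Y$ bounds the supremum.
\end{proof}

The next lemma comes from a loop equation, as in \cite{Jo}, in which the heights
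appear as an error term.

\begin{lemma}[Rigidity]\label{le:rigid}
  Let $p\geq2$, $R\geq1$ and $\Lambda:=1+\sum_{2^k\leq R}\|N_k(X)\|_{2p}$. Then
  \begin{equation}\label{eq:G}
    \limsup_{n\to\infty}\|G(-iR)-i\pi\|_p\leq C_p\Lambda/R,
  \end{equation}
  and $X$ satisfies $\|\int f\,d\al\|_p\leq C_p\Lambda$ for every bump $f$ of
  scale $R$. As $\Lambda\leq C_p\log(2R)$, the whole of Lemma \ref{le:count}
  applies to $X$.
\end{lemma}

\begin{proof}
  Let $c>0$ be a small constant, and set
  \[
  h(x):=cR\,\Im c_L(-iR-x)=c\sum_{l\in\mathbb Z}\frac{R^2}{R^2+(x+lL)^2},
  \qquad\psi(\ze):=h(x)\chi(y/Y).
  \]
  Here $\chi$ is a smooth cutoff, equal to $1$ on $[-1,1]$ and to $0$ outside
  $[-2,2]$. We have $|h'|\leq h/R$, and $\psi$ is $\frac12$-Lipschitz. Write
  $h_j=h(x_j)$ and $\psi_j=\psi(\ze_j)$. Change variables by
  $\ze_j\mapsto\ze_j\pm\psi_j$ in \eqref{eq:cyl}. By Taylor's formula,
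  $\dE e^{\pm S-CQ}\leq1$, where
  \[
  S:=\sum_j\partial_x\psi(\ze_j)+\be\sum_{j<k}(\psi_j-\psi_k)\Re c_L(\ze_j-\ze_k),
  \qquad
  Q:=\sum_j\partial_x\psi(\ze_j)^2+\sum_{j<k}\frac{(\psi_j-\psi_k)^2}{|\ze_j-\ze_k|^2}.
  \]
  Thus $\|S\|_p\leq C_p(1+\|Q\|_p)$.

  Let $s_{jk}:=(h_j-h_k)c_L(x_j-x_k)$ and $s_{jj}:=h'(x_j)$. For two low
  particles,
  \[
  |s_{jk}|+\frac{|\psi_j-\psi_k|}{|\ze_j-\ze_k|}\leq Cb_{jk},
  \qquad b_{jk}:=\frac{h_j+h_k}{R+|x_j-x_k|}.
  \]
  Group the low particles by unit intervals. We see that the single sums in $S$
  and $Q$, the sum of the $s_{jj}$, and the low pairs in $Q$ are all $O(1)$ in
  $L^p$. The pairs containing a high particle contribute
  $\be\sum_j\psi_j\Re F(\ze_j)$ to $S$, and at most
  $Y^{-1}\sum_j\psi_j^2\Im F(\ze_j)$ to $Q$. Both tend to $0$ in $L^p$ by Lemma
  \ref{le:bulk}. Hence $\limsup\|S\|_p\leq C_p$.

  We now replace the term of each low pair in $S$ by $\be s_{jk}$. By
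  \eqref{eq:count}, the sum of $b_{jk}$ over the low pairs with a height above
  $Y$ is $O(Y^{-1/(2p)}R\log n)$ in $L^p$, which tends to $0$. For the other
  pairs, the identity
  \[
  \Re\cot(u+iu')=\cot u\cdot\frac{\sin^2u}{\sin^2u+\sinh^2u'}
  \]
  bounds the error by $Cb_{jk}\,\kappa(\ze_j,\ze_k)$. Consider the pairs whose
  highest layer is $l$. Group them by blocks of length $\min(R,2^l)$, and apply
  \eqref{eq:count} and H\"older's inequality. If $2^l\leq R$, their total error
  has $L^p$ norm at most $C_p\|N_l(X_n)\|_{2p}$. If $2^l>R$, it has norm at
  most $C_p(R2^{-l})^{1/(2p)}\log(2^{l+1}/R)$. Summing over $l$, we obtain
  \[
  \limsup_{n\to\infty}\Bigl\|\sum_{j,k\text{ low}}s_{jk}\Bigr\|_p\leq C_p\Lambda.
  \]

  By the addition formula for the cotangent, the last sum equals
  $cR\,\Im(G(-iR)^2)$. The function $G^2+(\pi n_0/L)^2$ is holomorphic and
  periodic in the lower half plane, and vanishes at $-i\infty$. The theorem of
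  M.~Riesz, rotation invariance and $n_0/L\to1$ give
  \[
  \limsup_{n\to\infty}\|G(-iR)^2+\pi^2\|_p\leq C_p\Lambda/R.
  \]
  Since $\Im G(-iR)\geq0$, we have $|G(-iR)+i\pi|\geq\pi$, and \eqref{eq:G}
  follows.

  The argument is uniform over the scales in $[1,R]$. So for large $n$ and
  $1\leq|y|\leq R$, we have
  $\|G(\ze)+i\pi\operatorname{sign}y\|_p\leq C_p\Lambda/|y|$. The same holds
  for $0<|y|<1$, by comparison with $x\pm i$. For a bump $f$ of scale $R$, put
  $\tilde f(\ze)=(f(x)+iyf'(x))\chi(2y/R)$. Then
  $|\bar\partial\tilde f|\leq C|y|/R^2$, and the Cauchy--Pompeiu formula gives
  \[
  \sum_{\ze\in X_n\text{ low}}f(x)-\int f
  =-\frac1\pi\iint\bar\partial\tilde f(\ze)\,
  \bigl(G(\ze)+i\pi\operatorname{sign}y\bigr)\,dx\,dy.
  \]
  The right side has $L^p$ norm at most $C_p\Lambda$. By \eqref{eq:count}, the
  left side converges in law to $\int f\,d\al$. Fatou's lemma concludes the
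  proof.
\end{proof}

\begin{lemma}[Gibbs property]\label{le:dlr}
  The process $X$ satisfies \textbf{\emph{(G3)}}.
\end{lemma}

\begin{proof}
  We follow the truncation scheme of \cite{DHLM}. Fix a bounded rectangle $D$
  in $\dR\times J$. We claim that the field of the particles outside
  $B_M:=\{|x|\leq M,\ |y|\leq M^2\}$ satisfies
  \begin{equation}\label{eq:far}
    \sup_{\ze\in D}\Bigl|\sum_{\ze_j\notin B_M}c_L(\ze-\ze_j)
    -i\pi\frac{1-m}m\Bigr|\longrightarrow0
  \end{equation}
  in probability, as $n\to\infty$ and then $M\to\infty$.

  The high particles give the constant, by Lemma \ref{le:bulk}. With
  probability $1-O(1/M)$, every low particle outside $B_M$ has $|x_j|>M$. Put
  $R=\sqrt M$. By \eqref{eq:heights}, replacing $c_L(\ze-\ze_j)$ by
  $\Re c_L(-iR-x_j)$ for the low particles with $|x_j|>M$ produces an error
  $O(M^{-1/2})$ in $L^1$. The new sum is $\Re G(-iR)$ minus the terms with
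  $|x_j|\leq M$. The former is small by \eqref{eq:G}. The sum of the latter
  converges in law to $-\int_{-M}^Mx(x^2+R^2)^{-1}\,d\al$, which is small by
  Lemma \ref{le:count}. This proves \eqref{eq:far}.

  Let $\Pi_n$ be the Markov kernel which resamples the particles in $D$
  according to \eqref{eq:cyl}, keeping their number. Let $\Pi$ be the analogous
  kernel for \eqref{eq:dlr}, with $U$ generated by the points outside $D$. Let
  $\Pi^M$ be the same kernel with only the points of $B_M\setminus D$. By
  \eqref{eq:Wlim} and \eqref{eq:far}, the total variation distance between
  $\Pi_n(X_n,\cdot)$ and $\Pi^M(X_n,\cdot)$, as laws of the points in $D$,
  tends to $0$ in probability in the same double limit. If $\phi$ is a bounded
  continuous local function, then $\Pi^M\phi$ is almost surely continuous at
  $X$. From $\dE\phi(X_n)=\dE\Pi_n\phi(X_n)$ we therefore get
  \[
  \dE\phi(X)=\lim_{M\to\infty}\dE\Pi^M\phi(X)=\dE\Pi\phi(X).
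  \]
  So \eqref{eq:dlr} describes the conditional laws in bounded rectangles. Now
  consider the conditional law in a strip $I\times J$. Its restriction to the
  event that all inner heights lie in $[-T,T]$ is proportional to
  \eqref{eq:dlr}. The strip contains finitely many points, so \textbf{(G3)}
  follows by letting $T\to\infty$.
\end{proof}

It remains to show that points far from the wall are rare. We bring such a point
down to a random place near the wall, and push its new neighbors aside. The
random place is chosen so that all first order fluctuations cancel.

\begin{lemma}[Thinness]\label{le:thin}
  For every $\eps>0$, we have $\dE N_k(X)\leq C_\eps2^{(2-\be/2+\eps)k}$.
\end{lemma}

\begin{proof}
  Let $\de>0$ be small, let $T=2^k$ be large, and put $I:=(-2T/\de,2T/\de)$.
  Below, $C$ may depend on $\de$, but the constants in $O(\de)$ depend only on
  $\be$. Let $A$ be the event that:
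  \begin{itemize}
  \item above each interval of length $T^\de$ in $I$, there are at most
    $(1+\de)T^\de$ points, and at least $(1-\de)T^\de$ points of height at most
    $T^{\de/2}$;
  \item $\sum_{x\notin I}x^{-2}\leq1/T$ and $|\sum_{x\notin I}1/\ze|\leq1$.
  \end{itemize}
  By \eqref{eq:count}, the number of points higher than $T^{\de/2}$ above an
  interval of length $2T^\de$ is $O(T^{\de/2})$ in every $L^p$. With Lemma
  \ref{le:count} and a union bound, we get $\dP(A^c)=O(T^{-q})$ for every $q$.
  So it suffices to bound $\dE[N_k\mathbf1_A]$.

  Fix $\ze_1\in[0,T)\times[T/2,T)$. Take the harmonic measure at $\ze_1$ of the
  triangle with vertices $i\pm T/\de$ and $i+iT/\de$, and convolve it with the
  uniform law on the unit disc. Call the result $\omega$. Subharmonic functions
  are bounded at $\ze_1$ by their $\omega$-average. Since the triangle contains
  a half disc of radius $T/(2\de)$, we have $\omega(y\leq2)\geq1-O(\de)$. By
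  comparison with the half planes bounded by the three sides, $\omega$ and its
  horizontal marginal have densities at most $C/T$.

  Let $H$ be smooth and nondecreasing, with $H=0$ on $(-\infty,-1]$,
  $H(0)=1/2$, and $H=1$ on $[1,\infty)$. For $u$ in the support of $\omega$,
  set
  \[
  H_u(x):=H\Bigl(\frac{x-\Re u}{T^\de}\Bigr),\qquad
  \bar H:=\int H_u\,\omega(du),\qquad
  h_u:=H_u-\bar H,\qquad\Phi_u(\ze):=\ze+h_u(x).
  \]
  Then $|\bar H'|\leq C/T$, $|h_u'|\leq CT^{-\de}$, and $h_u$ is supported in
  $\frac34I$. By construction,
  \begin{equation}\label{eq:mean}
    \int h_u\,\omega(du)=0.
  \end{equation}

  Let $P(\ze_1,\ldots,\ze_N)$ be the normalized density \eqref{eq:dlr}, and
  suppose that the configuration lies in $A$. Then $|\partial_x^2U|\leq C/T$
  above $\frac34I$, and $|\partial_xU|\leq C$ near the support of $\omega$. Put
  \[
  P_u:=P(\Phi_uu,\Phi_u\ze_2,\ldots,\Phi_u\ze_N)\prod_{j\geq2}(1+h_u'(x_j)).
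  \]
  For small complex $z$ we have $\log|1+z|\geq\Re z-(1+\de)|z|^2/2$. Therefore
  \[
  \log P_u\geq\log P(u,\ze_2,\ldots,\ze_N)+\mathcal L(h_u)
  +\be\Sigma_1-\frac\be2(1+\de)\Sigma_2-C.
  \]
  Here $\mathcal L$ is the linear form which collects the first order terms
  involving only $\ze_2,\ldots,\ze_N$ and $U$. It does not depend on $u$. The
  other terms are
  \[
  \Sigma_1:=\sum_{j\geq2}\Re\frac{h_u(x_j)-h_u(\Re u)}{\ze_j-u},
  \qquad
  \Sigma_2:=\sum\Bigl(\frac{h_u(x)-h_u(x')}{x-x'}\Bigr)^2,
  \]
  the last sum running over the unordered pairs among $u,\ze_2,\ldots,\ze_N$.

  Since $N\leq CT$, both sums would be bounded by $C$ with $\bar H$ in place of
  $h_u$. Consider them with $H_u$ in place of $h_u$, and group the points by
  intervals of length $T^\de$. In $\Sigma_2$, the pairs with an abscissa within
  $T^\de$ of $\Re u$ contribute at most $C$. The other nonzero terms come from
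  pairs on opposite sides of $\Re u$. They equal $(x-x')^{-2}$, and their sum
  is at most $(1+\de)^2\log T+C$. In $\Sigma_1$, all terms are nonnegative. If
  $\Im u\leq2$, each point of height at most $T^{\de/2}$ with
  $|x_j-\Re u|>T^\de$ contributes $(1-o(1))/(2|x_j-\Re u|)$. Altogether,
  \[
  \Sigma_2\leq(1+O(\de))\log T+C
  \quad\text{and}\quad
  \int\Sigma_1\,\omega(du)\geq(1-O(\de))\log T-C.
  \]

  We now average over $u$. The term $\mathcal L(h_u)$ disappears by
  \eqref{eq:mean}. Since $W$ is linear, $\log P$ is subharmonic in its first
  variable. By Jensen's inequality, on $A$,
  \[
  P(\ze_1,\ldots,\ze_N)\leq CT^{-\be/2+O(\de)}\int P_u\,\omega(du).
  \]
  Multiply by $N$, integrate over $\ze_2,\ldots,\ze_N$, and take the
  expectation. After the change of variables $\Phi_u$, the last integral
  becomes the integral of the intensity of $X$ against the image of $\omega$
  under $u\mapsto\Phi_uu=u+\frac12-\bar H(\Re u)$. This image has density at
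  most $C/T$, and its support is covered by $CT$ unit squares, so the integral
  is at most $C$. Integrating over $\ze_1$ gives
  $\dE[N_k\mathbf1_A]\leq CT^{2-\be/2+O(\de)}$.
\end{proof}

\section{Proof of Theorem \ref{th:ring}}\label{se:ring}

\begin{proof}[Proof of Theorem \ref{th:ring}]
  The density has the form \eqref{eq:cyl} on the full cylinder, with $L=n$ and
  \[
  W_n(y)=n^2V(e^{-2\pi y/n})+(\be(n-1)+4)\pi y/n.
  \]
  The convergence \eqref{eq:Wlim} holds with $m=1$, and $|W_n''|\leq C$ for
  $|y|\leq n$. The proof of \eqref{eq:lip} is unchanged, and it gives
  $\rho_n(0)\leq C$. Since $V(t)-V(1)\geq c(t-1)^2$, it also gives
  \[
  \rho_n(y)\leq Ce^{-cy^2}\quad(y\leq n),\qquad
  \rho_n(y)\leq Ce^{-cn^2-4\pi y/n}\quad(y>n).
  \]
  The proof of \eqref{eq:crowd} applies to a unit disc $B$ at height
  $|y|\leq\sqrt n$, with $e^{Cr^2/n}$ replaced by a constant. It yields
  $\dE X_n(B)^p\leq C_pe^{-cy^2}$. Summing over unit discs, we get
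  $\|N_k(X_n)\|_p\leq C_p2^{-k}$ for $2^k\leq\sqrt n$. Every limit point thus
  satisfies \textbf{(G1)}.

  With probability tending to $1$, all the particles have $|y|\leq n^{1/4}$. We
  condition on this event. This preserves the limit points, the moment bounds
  and the rotation invariance. It affects neither horizontal changes of
  variables nor the conditional laws in a fixed rectangle. There are now no
  high particles, so the conclusion of Lemma \ref{le:bulk} is trivially true.
  The proofs of Lemmas \ref{le:rigid} and \ref{le:dlr} use only these
  properties and \eqref{eq:Wlim}, and they give \textbf{(G2)} and
  \textbf{(G3)}. We conclude with Theorem \ref{th:unique}, as in the proof of
  Theorem \ref{th:hard}.
\end{proof}

\end{document}
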